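\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage,hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\bF}{\mathbb F}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sB}{\mathscr B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
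\newcommand{\eps}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Local Langlands in families for tame $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a quasi-split tame $p$-adic group, with $p$ odd and prime to the order of the Weyl group. For every prime $\ell\neq p$ we identify the endomorphism ring of the Gelfand--Graev representation over $\Zl$ with the ring of functions on the stack of Langlands parameters. In depth zero the identification is the map of Fargues and Scholze. As a consequence, the generic irreducible mod-$\ell$ representations are in bijection with the semisimple mod-$\ell$ parameters, and the supercuspidal ones correspond to the irreducible parameters.
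\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{MSC2020: 22E50, 11S37, 20C20}
\footnotetext{Keywords: local Langlands in families, Gelfand--Graev representations, $\ell$-modular representations}}

\section{Introduction}

Let $G$ be a reductive group over a non-archimedean local field $F$ of residual characteristic $p$, and let $\ell\neq p$ be a prime. Suppose that $G$ is tame and that $p$ is prime to the order of its Weyl group. By work of Fintzen \cite{Fi1,Fi2} and of Henniart and Vign\'eras \cite{HV}, the supercuspidal $\Fl$-representations of $G(F)$ are then exactly those that Yu's construction produces from supercuspidal representations of finite reductive groups. To use them in number theory one also needs to know how they relate to Galois parameters, and whether congruences between representations match congruences between parameters. The local Langlands correspondence in families makes this precise. For quasi-split $G$ it predicts that the endomorphism ring of the Gelfand--Graev representation over $\Zl$ is the ring of invariant functions on the scheme of Langlands parameters.

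We construct such an isomorphism for all quasi-split groups in this setting and all $\ell\ne p$, and we lift it to the integral Bernstein center (Theorem \ref{Thm-main}). In depth zero it is the map of Fargues and Scholze \cite{FS}. In positive depth it is the Fargues--Scholze map of a twisted Levi subgroup, transported by the equivalences of Dat and Fintzen \cite{DF}. This classifies the generic irreducible $\Fl$-representations, and the supercuspidal ones among them, by Langlands parameters (Corollary \ref{Cor-class}). In positive depth our map depends on the choices made in \cite{DF}, and we do not prove that it equals the Fargues--Scholze map of $G$ itself. We do show that the latter is an integral isomorphism as soon as it is bijective on $\Ql$-points (Corollary \ref{Cor-FS}).

For $\mathrm{GL}_n$ the isomorphism is due to Helm and Moss \cite{HM}, and the mod-$\ell$ correspondence to Vign\'eras \cite{Vi}. Dat, Helm, Kurinczuk and Moss \cite{DHKM3} formulated the general conjecture and treated classical groups at banal primes. For unramified groups, Zhu's categorical correspondence \cite{Zhu} covers depth zero over $\Ql$ and, under a restriction on $\ell$, the unipotent part over $\Fl$. Our theorem includes the exceptional and the ramified groups, all depths and all non-banal primes. An essential input is the computation of Fargues--Scholze parameters on inertia by Cotner and Feng \cite{CF}.

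The proof has two parts. In depth zero we filter the endomorphism ring by the size of exponents. We identify the leading terms with a duality argument taken from Li and Shotton \cite{LS}, and we realize each of them as a trace on the cohomology of a Grothendieck--Springer fiber. In positive depth we follow the Gelfand--Graev representation along a broken line in the building. This shows that it is compatible with reduction to depth zero, up to taking finite sums and direct summands, a question left open in \cite{DF}. The compact subgroups used there go back to Rodier \cite{Ro} and Raskin \cite{Ra}, and the role of Kostant sections in genericity to DeBacker and Reeder \cite{DR}.

\section{The main theorem and corollaries}

Let $\bF_q$ be the residue field of $F$, and let $W_F\supset I_F\supset P_F$ be the Weil, inertia and wild inertia groups. Fix a Frobenius lift $\Fr$ and a topological generator $\tau$ of $I_F/P_F$, so that $\Fr\,\tau\,\Fr^{-1}=\tau^q$. Put $\Lambda=\Zl$ and fix $\sqrt q\in\Lambda$. Representations are smooth, and $i_M$ denotes normalized parabolic induction from a Levi subgroup $M$. We assume throughout:
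\begin{quote}
$p$ is odd, and every reductive $F$-group is connected, splits over a tamely ramified extension, and has absolute Weyl group of order prime to $p$.
\end{quote}

Let $\cZ_G$ be the center of the category $\Rep(G)$ of $\Lambda$-representations of $G(F)$. If $G$ is quasi-split with Whittaker datum $(U,\psi)$, we set
$$\cW_G=\cind_{U(F)}^{G(F)}\psi,\qquad \cE_G=\End_{\Lambda[G(F)]}(\cW_G).$$
An irreducible representation is \emph{generic} if it receives a non-zero map from $\cW_G$. Let $\cR_G$ be the ring of $\wh G$-invariant functions on the $\Lambda$-scheme of Langlands parameters of \cite{DHKM1,FS}. A superscript $0$ denotes the depth-zero factor of any of these objects. A semisimple parameter is \emph{irreducible} if it factors through no proper Levi subgroup of ${}^LG$. We use the following results.

\begin{enumerate}[(R1)]
\item \cite{DHKM1} We have $\cR_G=\prod_\phi\cR_{G,\phi}$, where $\phi$ runs over the \emph{wild parameters}, that is, the conjugacy classes of restrictions of parameters to $P_F$. Each factor is flat, reduced and of finite type over $\Lambda$. Its points over $\Ql$ or $\Fl$ are the conjugacy classes of semisimple parameters extending $\phi$. Over $\Ql$ the irreducible ones form finitely many orbits under unramified twists.

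\item \cite[Theorem 4.3]{BH} Each non-zero Bernstein component of $\cW_G\otimes\Ql$ has the center of its block as endomorphism ring. In particular $\cE_G$ is commutative, and its elements are determined by their values on the generic irreducible $\Ql$-representations.

\item \cite[Chapter IX]{FS} There is a map $\FS_G$ from $\cR_G$ to the Bernstein center over $\Ql$. It takes values in $\cZ_G$ if $\ell\nmid|\pi_0(Z(G))|$. The resulting parameters $\varphi^{\FS}_\pi$ are compatible with parabolic induction, twists, central characters, and homomorphisms that induce an isomorphism of adjoint groups. By \cite{DHKM2}, the maps $\FS_G:\cR_G\to\cZ_G$, $\cR_G\to\cR_M$ and $\cZ_G\to\cZ_M$ are finite in bounded depth. The last map describes the action of $\cZ_G$ on representations induced from $M$.

\item \cite[Theorems 1.1.1 and 10.2.1]{CF} The map $\pi\mapsto\varphi^\FS_\pi$ preserves depth. If $\pi$ is a non-singular supercuspidal $\Ql$-representation, then $\varphi_\pi^\FS$ agrees on $I_F$ with Kaletha's parameter. We need this only for the regular depth-zero representation attached to a maximally unramified elliptic torus $S$ and a character of $S(F)$, see \cite{Kal}. The $\chi$-data are then unramified, and the restriction to $I_F$ is the map $I_F\to\wh S\rtimes I_F=\wh T\rtimes I_F$ attached to that character.

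\item \cite{DF} We have $\Rep(G)=\prod_{(\phi,I)}\Rep^{\phi,I}(G)$. An index $(\phi,I)$ is represented by a twisted Levi subgroup $H=G_{\phi,I}$ dual to the centralizer of $\phi$, and a character $\theta$ of $H(F)$ whose parameter $W_F\to Z(\wh H)$ extends $\phi$. Write $\theta$ as a product of generic characters of depths $r_1>\dots>r_n>0$ along a twisted Levi sequence $G=G_1\supseteq\dots\supseteq G_{n+1}=H$. For $y$ in the enlarged building $\sB(H)$, with stabilizer $H_y$, Yu \cite{Yu} defines groups
\begin{align*}
K_{y,+}&=(G_1)_{y,\frac{r_1}2+}\cdots(G_n)_{y,\frac{r_n}2+}H_{y,0+},\\
K_{y,0+}&=(G_1)_{y,\frac{r_1}2}\cdots(G_n)_{y,\frac{r_n}2}H_{y,0+},\qquad K_y=K_{y,0+}H_y,
\end{align*}
a character $\hat\theta_y$ of $K_{y,+}$, and a Heisenberg--Weil representation of $K_y$. Let $\kappa_y$ be the quadratic twist of the latter used in \cite{DF}. The factor $\Rep^{\phi,I}(G)$ consists of the representations generated by their $\hat\theta_y$-eigenvectors for $y\in\sB(H)$. There is an equivalence $\cI:\Rep^0(H)\to\Rep^{\phi,I}(G)$ with
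$$\cI\big(\cind_{H_y}^{H(F)}\rho\big)\simeq\cind_{K_y}^{G(F)}(\kappa_y\otimes\rho)$$
for every representation $\rho$ of $H_y/H_{y,0+}$. Multiplication by an extension of $\phi$ that normalizes a pinning of $\wh H$ gives an isomorphism $\cR_{G,\phi}\simeq\cR_H^0$.
\end{enumerate}

\begin{Thm}\label{Thm-main}
Let $\ell$ be any prime different from $p$.
\begin{enumerate}[(a)]
\item For every reductive group $H$ as above, $\FS_H$ defines a map $\cR_H^0\to\cZ_H^0$. If $H$ is quasi-split, the composite $\cR^0_H\to\cZ^0_H\to\cE^0_H$ is an isomorphism for every Whittaker datum.
\item Let $G$ be quasi-split, and let $\mathrm L_G:\cR_G\to\cZ_G$ be the map that corresponds under {\rm(R5)} to the maps $\FS_{G_{\phi,I}}$ of {\rm(a)}. For every Whittaker datum the composite
$$\cR_G\xrightarrow{\ \mathrm L_G\ }\cZ_G\longrightarrow\cE_G$$
is an isomorphism.
\end{enumerate}
\end{Thm}

Through $\mathrm L_G$, every irreducible representation $\pi$ over $\Ql$ or $\Fl$ acquires a semisimple parameter $\varphi_\pi$. This assignment commutes with reduction modulo $\ell$, because $\mathrm L_G$ is defined over $\Lambda$.

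\begin{Cor}\label{Cor-class}
Let $G$ be quasi-split and let $C$ be $\Ql$ or $\Fl$. Then $\pi\mapsto\varphi_\pi$ is a bijection from the isomorphism classes of generic irreducible $C$-representations of $G(F)$ to the conjugacy classes of semisimple parameters $W_F\to{}^LG(C)$. A generic $\pi$ is supercuspidal if and only if $\varphi_\pi$ is irreducible.
\end{Cor}

\begin{proof}
We will see in the proof of Theorem \ref{Thm-main} that the $\phi$-component $\cW_G^\phi$ of $\cW_G$ is finitely generated and projective. The irreducible quotients of $\cW_G^\phi\otimes C$ therefore correspond to the simple modules over its endomorphism ring $\cR_{G,\phi}\otimes C$. This gives the bijection.

Let $d$ be the split rank of $Z(G)$. Call a $C$-point of $\cR_{G,\phi}$, or of $\End(\cW_G^\phi)$, \emph{large} if it lies in the closure of an irreducible component of the generic fiber of dimension greater than $d$. Any isomorphism preserves this notion.

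By Rodier's heredity theorem, which holds over $C$, an irreducible $\sigma$ is generic if and only if $i_M\sigma$ has a generic subquotient. By Theorem \ref{Thm-main}, $\cE_G$ and $\cE_M$ are quotients of $\cZ_G$ and $\cZ_M$. Using (R2), we see that $\cZ_G\to\cZ_M$ descends to a map $\cE_G\to\cE_M$. A generic $\pi$ fails to be supercuspidal exactly when its point comes from $\cE_M$ for some $M\neq G$.

It remains to see that, on both sides, the large points are those coming from proper Levi subgroups. The maps $\cR_G\to\cR_M$ and $\cE_G\to\cE_M$ are finite in bounded depth, so the images of the spectra are closed. The rings attached to $M$ are flat. Unramified twisting shows that all components of their generic fibers have dimension greater than $d$. Hence points coming from $M$ are large. Conversely, by (R1) and (R2), the $\Ql$-points that come from no proper Levi subgroup form a set of dimension at most $d$. So each component of larger dimension comes from some $M\ne G$, and so does its closure.
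\end{proof}

By \cite[Corollaries 2 and 3]{Fi2}, the irreducible parameters over $\Fl$ thus classify the generic representations that Yu's construction yields from supercuspidal representations of finite reductive groups.

\begin{Cor}\label{Cor-FS}
Let $G$ be quasi-split, $\ell\nmid|\pi_0(Z(G))|$ and $r\ge0$. Suppose that $\pi\mapsto\varphi_\pi^\FS$ is a bijection from the generic irreducible $\Ql$-representations of depth $r$ to the semisimple parameters of depth $r$. Then $\FS_G$ induces an isomorphism between the depth-$r$ factors of $\cR_G$ and $\cE_G$.
\end{Cor}

\begin{proof}
Let $\cR$ be the depth-$r$ factor of $\cR_G$. Both $\mathrm L_G$ and $\FS_G$ preserve depth, so Theorem \ref{Thm-main} turns $\FS_G$ into an endomorphism $\alpha$ of $\cR$. It is finite by (R3). The ring $\cR[1/\ell]$ is normal by (R2), and $\alpha$ is bijective on its points, so $\alpha$ is an automorphism of $\cR[1/\ell]$.

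Descend $\cR$ and $\alpha$ to the integers of a finite extension of $\mathbb Q_\ell$. The rings $\cR\subset\alpha^{-1}\cR\subset\alpha^{-2}\cR\subset\cdots$ lie in the normalization of $\cR$, which is a noetherian $\cR$-module. The chain is therefore stationary, and $\alpha(\cR)=\cR$.
\end{proof}

\section{Proof of Theorem \ref{Thm-main}}

We first write the Gelfand--Graev representation as a sum of compact inductions from pro-$p$ groups. We then prove (a), and finally reduce (b) to (a). A representation is said to \emph{contain} a character of a pro-$p$ group if the corresponding eigenspace is non-zero. The letter $\eps$ denotes a sufficiently small positive number.

\subsection{A decomposition of the Gelfand--Graev representation}

Fix a character $\Psi:F\to\Lambda^\times$ that is trivial on the maximal ideal but not on the ring of integers. Let $H$ be quasi-split, with Lie algebra $\fh$ and absolute Weyl group $W_H$. For $t>0$, the Moy--Prasad isomorphism and $\Psi$ attach to $Y\in\fh^*_{x,-t}/\fh^*_{x,-t+}$ a character $\chi_Y$ of $H_{x,t}/H_{x,t+}$.

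We write a Whittaker datum as $(B=TU,f)$. Here $f\in\fh^*(F)$ is non-zero on each simple root space and vanishes on $\ft$ and on the other root spaces, and $\psi=\Psi\circ f$ on $U/[U,U]$. Let $\bar B=T\bar U$ be the opposite Borel subgroup. Grade $\fh$ by the height of roots, and let $\rho^\vee$ be half the sum of the positive coroots. The form $f$ determines a pinning, hence a point $x_0$ of the apartment of $T$ that is hyperspecial over the splitting field of $T$. Put
$$x_t=x_0+t\rho^\vee ,$$
so that $f\in\fh^*_{x_t,-t}$. There is an integer $N$, depending only on $H$, such that for $t\notin\frac1N\bZ$ the quotient $H_{x_t,t}/H_{x_t,t+}$ is concentrated in height one and $U_{x_t,0}=U_{x_t,0+}$. Let $F^{\rm tr}$ be the maximal tamely ramified extension of $F$, and put $\ft^*_{[t]}=\ft^*(F^{\rm tr})_{-t}/\ft^*(F^{\rm tr})_{-t+}$.

\begin{Lemma}\label{Lemma-slice}
Let $t>0$ be rational, $x=x_t$ and $Y\in\fh^*_{x,-t}/\fh^*_{x,-t+}$.
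\begin{enumerate}[(a)]
\item The group $U_{x,0}/U_{x,0+}$ acts freely on the set of those $Y$ that agree with $f$ on $\fu$. Taking semisimple parts identifies the set of orbits with the set of Galois-invariant elements of $\ft^*_{[t]}/W_H$.
\item If $Y$ agrees with $f$ on $\fu$ and $0<s<t$, then every character of $U_{x,s}/U_{x,s+}$ has the form $\chi_Y([g,\cdot\,])$ with $g\in H_{x,t-s}$.
\item If $Y$ agrees with $f$ in all heights $\le1$, then $Y$ is conjugate to $f$ under $\bar U_{x,0}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (b) we may assume that $s$ is rational. Choose a tame Galois extension $E/F$ that splits $T$ and whose value group contains $t$ and $s$. The reductive quotient $\mathsf H$ of $H_E$ at $x$ has the same root datum as $H$. The non-zero graded pieces of $\fh(E)$ and $\fh^*(E)$ are its adjoint and coadjoint representations. The Galois group acts semilinearly, and the objects over $F$ are the invariants. As $E/F$ is tame, semilinear representations over the residue field have no higher Galois cohomology. So taking invariants is exact, and $H^1$ vanishes for the unipotent radical of any Galois-stable Borel subgroup of $\mathsf H$.

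Since $p\nmid|W_H|$, the algebra $\Lie\mathsf H$ is the sum of its center and a self-dual semisimple part, and Kostant's theory applies \cite[\S3]{Ri}. The elements of $f+(\Lie\mathsf U)^\perp$ are regular, and this affine space is a $\mathsf U$-torsor over $(\Lie\mathsf T)^*/W_H$. This gives (a). It also shows that $u\mapsto\ad^*(u)Y$ is injective on $\Lie\mathsf U$, and (b) is the dual statement. For $Y=f$ the dual statement says that $u\mapsto\ad^*(u)f$ maps the part of height $-j$ onto the dual of the part of height $j+1$, for all $j\geq 1$. In (c) we can therefore remove the components of $Y-f$ one height at a time.
\end{proof}

Let $S_t$ be a set of representatives for the orbits in (a), with $f\in S_t$. For irrational $t$ put $S_t=\{f\}$. Then $S_t=\{f\}$ whenever $t\notin\frac1N\bZ$. If $Y$ agrees with $f$ on $\fu$, then $\psi$ and $\chi_Y$ glue to a character $\psi_Y$ of
$$L_t=U_{x_t,0+}H_{x_t,t}.$$
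The group $L_\eps=H_{x_\eps,\eps}=H_{x_\eps,0+}$ is a pro-$p$ Iwahori subgroup. Inducing $\psi_f$ from it to $H_{x_0,0}$ gives the Gelfand--Graev representation $\Gamma_H$ of the finite group $H_{x_0,0}/H_{x_0,0+}$.

\begin{Lemma}\label{Lemma-GG}
There is an isomorphism
$$\cW_H\simeq\cind_{H_{x_0,0}}^{H(F)}\Gamma_H\ \oplus\ \bigoplus_{t>0}\ \bigoplus_{Y\in S_t\setminus\{f\}}\cind_{L_t}^{H(F)}\psi_Y ,$$
and the first summand is $\cW_H^0$. For $Y\in S_t\setminus\{f\}$, a representation of $H(F)$ contains $\psi_Y$ if and only if it contains $\chi_Y$.
\end{Lemma}

\begin{proof}
Let $V$ be a representation, let $V(t,Y)$ be its $\psi_Y$-eigenspace for $L_t$, and put $x=x_t$. Inspecting affine roots gives $L_{t-\eps}=L_t$ and $L_{t+\eps}=U_{x,0}H_{x,t+}$. The $\psi_f$-eigenspace of $U_{x,0+}H_{x,t+}$ is the direct sum of the $V(t,Y)$ over all $Y$ that agree with $f$ on $\fu$. The group $U_{x,0}/U_{x,0+}$ permutes these summands freely. Averaging against $\psi^{-1}$ over $U_{x,0}$ thus gives an isomorphism
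$$\bigoplus_{Y\in S_t}V(t,Y)\simeq V(t+\eps,f).$$
In particular the $V(t,f)$ form a direct system with injective transition maps. The groups $U_{x_t,0+}$ exhaust $U(F)$, so the limit injects into the coinvariants $V_{U,\psi}$. It also surjects, because $L_t=U_{x_t,0+}(L_t\cap\bar B(F))$ and the second factor shrinks to $1$. Applying this to $V=C_c^\infty(H(F),\Lambda)$, with $\Psi^{-1}$ in place of $\Psi$, gives the decomposition.

For $Y\in S_t\setminus\{f\}$ the element $Y$ is not nilpotent. So $\chi_Y$ is an unrefined minimal $K$-type, and the corresponding summand has depth $t$ by \cite{MP}.

Finally, suppose that $V$ contains the restriction of $\psi_Y$ to $U_{x,s+}H_{x,t}$, where $0<s<t$. Then it contains some extension of this character to $U_{x,s}H_{x,t}$. By Lemma \ref{Lemma-slice}(b), all extensions are conjugate under $H_{x,t-s}$. The last assertion follows by descending induction on $s$.
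\end{proof}

\subsection{Depth zero}

Until the end of Lemma \ref{Lemma-induced} we assume that $H$ is quasi-split and that $Z(H)$ is an induced torus. Put $x=x_0$, and let $L\subset M$ denote standard Levi subgroups. Extensions of permutation lattices split, so the center $Z_L$ is an induced torus with $Z_M$ as a direct factor. It follows that the stabilizer of $x$ in the reduced building of $M$ is $Z_M(F)M_{x,0}$, and that the reductive quotient $\mathsf M$ of $M_{x,0}$ has connected center. By (R3) and (R4) we have maps $\FS_M:\cR^0_M\to\cE^0_M$ for every $\ell$. We use the finite Galois form of $L$-groups.

The maximal torus of $\mathsf M$ is dual to the torus $\wh T_\tau$ of coinvariants, and its Weyl group is $W_M^\tau$. The quotient $\wh T_\tau/W_M^\tau$ also classifies the semisimple $\wh M$-conjugacy classes in the coset $\wh M\tau$ over $\Ql$. Twisted characters of Weyl modules show that each element of
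$$\cA_M=\Lambda[\wh T_\tau]^{W_M^\tau}$$
extends to an invariant function on $\wh M\tau$ over $\Lambda$. Evaluating it at $\varphi(\tau)$ gives an element of $\cR^0_M$. Likewise each $c\in Z_M(F)$ gives an element of $\cR_M^0$, namely the value at $c$ of the central character attached to $\varphi$.

Let $\Sigma_M$ be the set of $s\in(\wh T_\tau/W_M^\tau)(\Ql)$ with $\Fr(s)=s^q$. This is the set of semisimple classes of the dual group $\mathsf M^*(\bF_q)$, and we write $C_s$ for the centralizer of $s$ in that group. By \cite[Theorem 10.7]{DL} we have $\Gamma_M\otimes\Ql=\bigoplus_{s\in\Sigma_M}\gamma_s$, where $\gamma_s$ is irreducible, lies in the series of $s$, and satisfies
\begin{equation}\label{eq-dim}
\frac{\dim\gamma_s}{|\mathsf M(\bF_q)|_{p'}}=\frac{|C_s|_p^2}{|C_s|}.
\end{equation}

\begin{Lemma}\label{Lemma-inertia}
\begin{enumerate}[(a)]
\item Let $\sigma$ be a generic cuspidal $\Ql$-representation of $L(F)$ of depth zero. Then $\sigma$ is compactly induced from $Z_L(F)L_{x,0}$, the parameter $\varphi_\sigma^\FS$ is irreducible, and the connected centralizer of $\varphi^\FS_\sigma(\tau)$ in $\wh L$ is a torus.
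\item For $s\in\Sigma_M$, the representation $\cind_{M_{x,0}}^{M(F)}\gamma_s$ lies in a single Bernstein block. For every irreducible $\pi$ in this block, the class of $\varphi^\FS_\pi(\tau)$ is $s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{Lemma-GG}, $\sigma$ contains some $\gamma_s$. By \cite[\S6]{MP}, $\gamma_s$ is cuspidal and $\sigma$ is induced from an extension of $\gamma_s$ to $Z_L(F)L_{x,0}$. Cuspidality of $\gamma_s$ means that $s$ comes from no proper standard Levi subgroup. Then $s$ has trivial stabilizer in $W_L^\tau$, and $\pm\gamma_s$ is a Deligne--Lusztig character. So (R4) applies, and $\varphi_\sigma^\FS(\tau)$ has class $s$. In particular $\varphi^\FS_\sigma$ is irreducible. The Weyl group of the connected centralizer of $\varphi_\sigma^\FS(\tau)$ embeds into the stabilizer of $s$, so it is trivial. This proves (a).

In (b), the cuspidal support of $\gamma_s$ is $\gamma_{s'}$ for some $L\subset M$ and some $s'\in\Sigma_L$ above $s$. The extensions of $\gamma_{s'}$ to $Z_L(F)L_{x,0}$ are unramified twists of one another. The claim now follows from \cite[Theorem 6.11]{MP}, the proof of (a), and (R3).
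\end{proof}

Fix an inner product on $X_*(T)\otimes\bR$ that is invariant under the Weyl and Galois groups. Let $\fa_L$ be the subspace spanned by the $F$-rational cocharacters of $Z_L$. The unramified characters $\xi$ of $L(F)$ are the characters of a lattice in $\fa_L$, namely the image of $L(F)$. For $z\in\cE^0_M$, $L\subset M$ and $\sigma$ as in Lemma \ref{Lemma-inertia}(a), the value of $z$ on $i_L(\sigma\xi)$ is a finite sum $\sum_\nu z_\nu(\sigma)\xi(\nu)$ with $\nu\in\fa_L$. We call $\nu$ an \emph{exponent} of $z$ if $z_\nu(\sigma)\ne0$ for some $(L,\sigma)$. For $z\neq0$, let $\|z\|$ be the largest length of an exponent. These numbers lie in a discrete set.

\begin{Lemma}\label{Lemma-basic}
If $z\in\cE_M^0$ has $\nu\in\fa_M$ as its only exponent, then $z=\FS_M(ca)$ for some $a\in\cA_M$ and some $c\in Z_M(F)$ with image $\nu$.
\end{Lemma}

\begin{proof}
Choose $(L,\sigma)$ with $z_\nu(\sigma)\neq0$. By Lemma \ref{Lemma-inertia}(a), we have $\sigma\xi\simeq\sigma$ whenever $\xi$ is trivial on $Z_L(F)$. So $\nu$ lies in the image of $Z_L(F)$. As $Z_M$ is a direct factor of $Z_L$, it is the image of some $c\in Z_M(F)$. Dividing by $c$, we may assume that $\nu=0$.

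Now $z$ is a scalar on each Bernstein block. By Lemma \ref{Lemma-inertia}(b) it acts on $\cind\gamma_s$ by a scalar $z(s)$. It therefore preserves the lattice $\Gamma_M=\cW^0_M\cap(\Gamma_M\otimes\Ql)$, and so lies in $\End(\Gamma_M)$. We view $\End(\Gamma_M)$ as a ring of functions on $\Sigma_M$. The same argument applies to $\FS_M(a)$ for $a\in\cA_M$, and shows that $\End(\Gamma_M)$ contains the function $s\mapsto a(s)$.

Let $\mathcal B$ be the $\Lambda$-span of the Brauer characters of $\mathsf M^*(\bF_q)$ in characteristic $p$. It is a subring and a lattice in the space of functions on $\Sigma_M$. The derived group of $\mathsf M^*$ is simply connected, so every simple module of $\mathsf M^*(\bF_q)$ in characteristic $p$ extends to the algebraic group. Thus $\mathcal B$ lies in the image of $\cA_M$, and hence in $\End(\Gamma_M)$. The determinant of the Cartan matrix is a power of $p$, so $\mathcal B$ is self-dual for the form
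$$\langle b,b'\rangle=\sum_{s\in\Sigma_M}\frac{b(s)b'(s)}{|C_s|}.$$
The Steinberg character $\mathrm{St}(s)=\pm|C_s|_p$ lies in $\mathcal B$. Its values are units of $\Lambda$, so it is a unit of $\mathcal B$.

The ring $\End(\Gamma_M)$ is a corner of the group ring $\Lambda[\mathsf M(\bF_q)]$. For $b\in\mathcal B$, the coefficient of the identity element in $zb$ lies in $\Lambda$. By \eqref{eq-dim} it equals $\langle z,b\,\mathrm{St}^2\rangle$ up to a power of $p$. Self-duality gives $z\in\mathcal B$.
\end{proof}

The Harish-Chandra restriction of $\Gamma_H$ is $\Gamma_M$. By the Iwasawa decomposition we get $\Hom(\cW_H^0,i_MV)\simeq\Hom(\cW_M^0,V)$, naturally in $V$. This yields a map $\cE_H^0\to\cE^0_M$, and the value of the image of $z$ on a generic $\pi$ is the value of $z$ on $i_M\pi$. As a Hecke algebra, $\cE_M^0$ is graded by the image of $M(F)$ in $\fa_M$. The homogeneous part of degree $\nu$ collects the exponents whose orthogonal projection to $\fa_M$ is $\nu$.

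Let $\nu\in\fa_T$ be dominant, with centralizer $M$. For $z\in\cE_H^0$, let $z^{[\nu]}\in\cE_M^0$ be the part of degree $\nu$ of the image of $z$. We record two facts.
\begin{itemize}
\item If $\|z\|\le|\nu|$, then $z^{[\nu]}$ has no exponent other than $\nu$.
\item If $z\ne0$, then $z^{[\nu]}\ne0$ for some dominant $\nu$ with $|\nu|=\|z\|$. Indeed, any triple $(L,\sigma,\nu)$ is conjugate to one with $L$ standard and $\nu$ dominant.
\end{itemize}
The next lemma, which is the key to part (a), realizes each such leading term by a function on parameters.

\begin{Lemma}\label{Lemma-lift}
Let $\nu$ be dominant with centralizer $M$, let $c\in Z_M(F)$ have image $\nu$, and let $a\in\cA_M$. There is $b\in\cR^0_H$ such that $\FS_H(b)^{[\nu]}=\FS_M(ca)$, and such that every exponent of $\FS_H(b)$ is either shorter than $\nu$ or conjugate to $\nu$ under $W_H$.
\end{Lemma}

\begin{proof}
If $M=H$ we take $b=ca$, so assume that $M\neq H$.

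\emph{Construction of $b$.} Write a tame parameter as $(\varphi(\Fr),\varphi(\tau))=(\Fr\,h,g)$ with $h\in\wh H$ and $g\in\wh H\tau$. The defining relation is $hgh^{-1}=\Phi(g)$, where $\Phi(g)=\Fr^{-1}g^q\,\Fr$. The map $\Phi$ is an endomorphism of the stack $\cX_H=[\wh H\tau/\wh H]$. A perfect complex $\cK$ on $\cX_H$ with a morphism $\beta:\Phi^*\cK\to\cK$ therefore defines an element $\tr(\cK,\beta)\in\cR_H^0$, namely the trace of
$$\cK_g\xrightarrow{\ h\ }\cK_{\Phi(g)}\xrightarrow{\ \beta\ }\cK_g .$$

The function $c$ is a character of the diagonalizable group of tame cocycles with values in $\wh M/\wh M_{\rm der}$, and it is trivial on coboundaries. Hence $ca=\mu(h)u(g)$ for a character $\mu$ of $\wh M$ and a function $u$ on $\wh M\tau$ whose product is invariant on all of $\Fr\,\wh M\times\wh M\tau$. In other words $ca=\tr(\cL,u)$, where $\cL$ is the line bundle on $\cX_M$ attached to $\mu$. Twisting by unramified characters shows that the Galois average of $\mu$ is $\nu$.

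Let $\wh Q$ be the parabolic subgroup with Levi factor $\wh M$ for which the roots in the unipotent radical pair negatively with $\nu$. The map $\mathrm{pr}:[\wh Q\tau/\wh Q]\to\cX_H$ is a projective morphism of smooth stacks, and it commutes with $\Phi$. Pull $\cL$ back to its source and put $\cK=R\,\mathrm{pr}_*\cL$. Let $\beta$ be the base change morphism $\Phi^*R\,\mathrm{pr}_*\cL\to R\,\mathrm{pr}_*\Phi^*\cL$ followed by $u$. We set $b=\tr(\cK,\beta)$.

\emph{A fixed point formula.} Let $(L,\sigma)$ be as in Lemma \ref{Lemma-inertia}(a), where $L$ is now any standard Levi subgroup. Put $\varphi=\varphi_\sigma^\FS$, $g=\varphi(\tau)$ and $\mathsf F=\varphi(\Fr)$. Let $\wh A$ be the identity component of $Z(\wh L)^{W_F}$. The parameters of the unramified twists of $\sigma$ are $\varphi_\zeta=(\zeta\mathsf F,g)$ with $\zeta\in\wh A$.

Let $\cY=\wh H/\wh Q$. The element $g$ has finite order, so $\cY^g$ is smooth. The derived fiber of $\mathrm{pr}$ at $g$ is the derived intersection of the graph of $g$ with the diagonal of $\cY\times\cY$. Its structure sheaf therefore has homology sheaves $\Omega^i_{\cY^g}$. It follows that $b(\varphi_\zeta)$ is the alternating sum of traces on the groups $H^j(\cY^g,\cL\otimes\Omega^i)$, for $\wh A$-equivariant maps of sheaves that cover the action of $\zeta\mathsf F$ on $\cY^g$.

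Each component of the fixed locus of $\wh A$ in $\cY^g$ is projective and homogeneous under the torus $(\wh L^g)^\circ$, hence a point. Some power of $\mathsf F$ lies in $\wh A$, because $\varphi$ is irreducible. For general $\zeta$, the fixed points of $\zeta\mathsf F$ are thus non-degenerate, and they are the points $y\in \cY^g$ fixed by both $\wh A$ and $\mathsf F$. The Woods Hole formula \cite[Expos\'e III, 6.12]{SGA5} gives
\begin{equation}\label{eq-WH}
b(\varphi_\zeta)=\sum_y\alpha_y(\zeta)D_y(\zeta),\qquad
D_y(\zeta)=\frac{\sum_i(-1)^i\tr\big(\zeta e_i\mid\wedge^iT^*_y\big)}{\det\big(1-\zeta\mathsf F\mid T_y^*\big)} .
\end{equation}
Here $T_y^*$ is the cotangent space of $\cY^g$, the $e_i$ are endomorphisms that commute with $\wh A$, and $e_0=1$. The factor $\alpha_y(\zeta)$ is the value of $ca$ on the parameter for $M$ obtained from $\varphi_\zeta$ by moving $y$ to the base point and projecting to ${}^LM$.

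\emph{The exponents.} The function $\alpha_y$ is a multiple of a character $\mu_y$ of $\wh A$. Since $\wh A$ commutes with $\varphi$, its image in $\wh M/\wh M_{\rm der}$ at $y$ is fixed by the Galois group. We may therefore compute $\mu_y$ with $\nu$ in place of $\mu$. If $y\in\wh Lw\wh Q/\wh Q$ with $w\in W_H$, then $\mu_y$ is the orthogonal projection of $w\nu$ to $\fa_L$. So $|\mu_y|\le|\nu|$, with equality only if $w\nu\in\fa_L$. In that case $y=w\wh Q$ is determined by $\mu_y=w\nu$, and all weights of $T_y^*$ pair negatively with $\mu_y$.

Let $\nu'\in\fa_L$ satisfy $|\nu'|\ge|\nu|$. Define the degree of a Laurent polynomial on $\wh A$ as the largest inner product of one of its exponents with $\nu'$, and extend this to rational functions. Each $D_y$ has degree at most $0$. Each $\alpha_y$ has degree less than $|\nu'|^2$ unless $\mu_y=\nu'$. This happens for at most one $y$, and then $\nu'\in W_H\nu$ and $D_y-1$ has negative degree. By \eqref{eq-WH}, the term of exponent $\nu'$ in $b(\varphi_\zeta)$ is $\alpha_y$ if such a $y$ exists, and is zero otherwise. For $L\subset M$ and $\nu'=\nu$, the point $y$ is the base point and $\alpha_y(\zeta)=(ca)(\varphi_\zeta)$. This proves the lemma.
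\end{proof}

\begin{Lemma}\label{Lemma-induced}
If $Z(H)$ is an induced torus, then $\FS_H:\cR^0_H\to\cE_H^0$ is an isomorphism.
\end{Lemma}

\begin{proof}
Let $0\neq z\in\cE_H^0$. For each dominant $\nu$ with $|\nu|=\|z\|$ and $z^{[\nu]}\ne0$, Lemmas \ref{Lemma-basic} and \ref{Lemma-lift} give an element $b_\nu$ with $\FS_H(b_\nu)^{[\nu]}=z^{[\nu]}$. The difference $z-\sum_\nu\FS_H(b_\nu)$ is zero or has smaller norm than $z$. Surjectivity follows by induction.

The ring $\cR_H^0$ is flat and reduced. For injectivity it thus suffices to show that every tame semisimple $\varphi$ over $\Ql$ is the parameter of a generic representation of depth zero. The class of $g=\varphi(\tau)$ lies in $\Sigma_H$. By Lemma \ref{Lemma-inertia} we may assume, after conjugation, that $g=\varphi^\FS_\sigma(\tau)$ for some $(L,\sigma)$. Let $\mathsf F$ and $\wh A$ be attached to $\sigma$ as above, so that $\varphi(\Fr)\in\wh H^g\,\mathsf F$.

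The group $\wh H_{\rm der}$ is simply connected, so $\wh H_{\rm der}^g$ is connected \cite[Theorem 8.1]{St}. The group $(\wh H/\wh H_{\rm der})^\tau$ is a torus because $Z(H)$ is induced, and $Z(\wh H)^\tau$ surjects onto it. Hence $\wh H^g$ is connected. The centralizer of $\wh A$ in $\wh H^g$ is the torus $(\wh L^g)^\circ$. So a general cocharacter of $\wh A$ defines a Borel pair of $\wh H^g$, and this pair is stable under $\mathsf F$.

It follows that every semisimple element of $\wh H^g\,\mathsf F$ is $\wh H^g$-conjugate to some $\zeta\mathsf F$, with $\zeta$ in the identity component of the $\mathsf F$-fixed points of $(\wh L^g)^\circ$. This identity component is $\wh A$, since $\varphi_\sigma^\FS$ is irreducible. Thus $\varphi$ is the parameter of the generic subquotient of some $i_L(\sigma\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-main}(a)]
Let $H$ be arbitrary. Embed $Z(H)$ into a tame induced torus $Z'$, and put $H'=(H\times Z')/Z(H)$, $D=H'/H$ and $\Delta=D(F)/D(F)_{0+}$.

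The scheme of tame cocycles for $H'$ is a torsor over the one for $H$, under the group of tame cocycles for $D$. Indeed, the obstruction to lifting lies in the cokernel of a map of tori $\wh D^2\to\wh D$. This map is faithfully flat, because $\Fr-q$ is an isogeny of $\wh D_\tau$. By the correspondence for tori, the group of tame cocycles for $D$ modulo coboundaries is $\Spec\Lambda[\Delta]$. So $\cR^0_{H'}$ is graded by $\Delta$, and its part of degree zero is $\cR_H^0$.

The group $H'_{y,0+}$ surjects onto $D(F)_{0+}$ with kernel $H_{y,0+}$. Hence $\cind_{H'_{y,0+}}^{H'(F)}\Lambda$ is graded by $\Delta$ according to supports, and its part of degree zero is $\cind_{H_{y,0+}}^{H(F)}\Lambda$. The center of $H'$ is connected, so $\FS_{H'}$ is integral. It respects the gradings because it is compatible with twists. By (R3) it follows that $\FS_H(\cR_H^0)$ preserves all the lattices $\cind_{H_{y,0+}}^{H(F)}\Lambda$. These are projective generators of $\Rep^0(H)$, so $\FS_H(\cR_H^0)\subset\cZ_H^0$.

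If $H$ is quasi-split, Lemma \ref{Lemma-GG} shows in the same way that $\cE^0_{H'}$ is graded by $\Delta$ with $\cE_H^0$ in degree zero. The isomorphism of Lemma \ref{Lemma-induced} for $H'$ is graded, and its part of degree zero is the map $\cR_H^0\to\cE_H^0$.
\end{proof}

\subsection{Descent to twisted Levi subgroups}

Let $H$ be quasi-split with Whittaker datum $(B,f)$. Let $t>0$, $Y\in S_t\setminus\{f\}$ and $x=x_t$. We attach to $(t,Y)$ a twisted Levi subgroup $H'$, a Whittaker datum for it, and a character. Any choices involved are fixed once and for all.

Keep the notation of the proof of Lemma \ref{Lemma-slice}, enlarging $E$ if necessary. Let $Y=X+Y_{\rm n}$ be the Jordan decomposition. The centralizer $\mathsf H'$ of $X$ is a Galois-stable Levi subgroup of $\mathsf H$, and its Weyl group is the stabilizer of $X$ in $W_H$. Since $Y$ is regular, $Y_{\rm n}$ is regular nilpotent for $\mathsf H'$. It therefore vanishes on the Lie algebra of a unique Borel subgroup $\bar{\mathsf B}'$ of $\mathsf H'$.

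By the vanishing of Galois cohomology, $\bar{\mathsf B}'$ contains a Galois-stable maximal torus. By the same vanishing and successive approximation, this torus lifts to a maximal $F$-torus $T'$ of $H$ whose apartment over $E$ contains $x$. The roots of $\mathsf H'$ and $\bar{\mathsf B}'$ define a twisted Levi subgroup $H'\supset T'$ of $H$ and a Borel subgroup $\bar B'$ of $H'$, both defined over $F$. Let $B'$ be the opposite Borel subgroup, and lift the height-one part of $Y_{\rm n}$ to an $F$-rational form $f'$. Then $(B',f')$ is a Whittaker datum for $H'$, and we may take $x'_t=x$. By Lemma \ref{Lemma-slice}(c), $Y$ is $H_{x,0}$-conjugate to $X+f'$.

Lift $X$ to an $F$-rational linear form on the Lie algebra of the torus $H'/H'_{\rm der}$. Choose a character $\theta$ of $(H'/H'_{\rm der})(F)$ of $p$-power order that is given by $X$ on the subgroup of depth $t$. As a character of $H'(F)$, it is $H$-generic of depth $t$. Write $\fh=\fh'\oplus\fn$, where $\fn$ is the sum of the remaining root spaces. For $y\in\sB(H')$ we use Yu's groups
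$$J_y=(H',H)_{y,(t,\frac t2)}\quad\text{and}\quad J_{y,+}=(H',H)_{y,(t+,\frac t2+)} .$$
The first index is the depth along $\fh'$, and the second is the depth along $\fn$.

\begin{Lemma}\label{Lemma-pairing}
Let $y,y'\in\sB(H')$, $Z\in\fh'^*_{y,-t}\cap\fh'^*_{y',-t+}$ and $0<s<t$. Then $(a,b)\mapsto(X+Z)([a,b])$ is a perfect pairing between $\fn_{y,s}/\fn_{y,s+}$ and $\fn_{y,t-s}/\fn_{y,(t-s)+}$.
\end{Lemma}

\begin{proof}
We may pass to a tame extension and use root vectors $e_\alpha$ for an apartment containing $y$ and $y'$. The form $X$ pairs $e_\alpha$ with $e_{-\alpha}$ by a unit, and with no other root vector. The form $Z$ can pair $e_\alpha$ non-trivially with $e_{-\beta}$ only if $\alpha(y'-y)<\beta(y'-y)$. So the matrix is triangular with invertible diagonal.
\end{proof}

The following notion lets us iterate the passage from $H$ to $H'$. Let $0<r\le\infty$, with the convention $H_{y,\infty}=1$. An \emph{$r$-system} on $H$ is a family of representations $V_y$ of $H_{y,0}$, for $y\in\sB(H)$, with the following property. For every $y$ and every $y'$ close enough to $y$, if $L$ is an open subgroup with $H_{y',r}\subset L\subset H_{y,0+}$ and $\chi$ is a character of $L$ trivial on $H_{y',r}$, then $V_y$ contains $\chi$ if and only if $V_{y'}$ does. A representation $V$ of $H(F)$ gives the $\infty$-system $V_y=V$.

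\begin{Lemma}\label{Lemma-descent}
Let $(V_y)$ be an $r$-system on $H$ with $t<r$. For $y\in\sB(H')$ put $V'_y=V_y^{J_{y,+}}\otimes\theta^{-1}$.
\begin{enumerate}[(a)]
\item The family $(V'_y)$ is a $t$-system on $H'$.
\item $V_x$ contains $\chi_Y$ if and only if $V'_x$ contains the character $\chi_{f'}$ of $H'_{x,t}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Take $y'$ so close to $y$ that $J_{y,+}\subset J_{y',+}\subset J_y$, $H'_{y',t}\subset H'_{y,t}$ and $H_{y',r}\subset H_{y,t+}$. Let $H'_{y',t}\subset L\subset H'_{y,0+}$, and let $\chi$ be a character of $L$ trivial on $H'_{y',t}$. Extend $\theta\chi$ to a character $\eta$ of $LJ_{y',+}$ that is trivial on $J_{y',+}$. Then $V'_{y'}$ contains $\chi$ if and only if $V_{y'}$ contains $\eta$, hence if and only if $V_y$ contains $\eta$. On the other hand, $V'_y$ contains $\chi$ if and only if $V_y$ contains the restriction of $\eta$ to $LJ_{y,+}$. We assume the latter and show that $V_y$ contains $\eta$.

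Put $A=LH'_{y,t}J_{y,+}$ and $A'=AJ_{y',+}$. We have
$$[J_y,A]\subset J_{y,+}\quad\text{and}\quad[J_{y',+},J_{y',+}]\subset H'_{y',t+}J_{y,+}.$$
So $A'$ acts on the given eigenspace through an abelian quotient, and some character $\eta'$ of $A'$ occurs there. Its restriction to $H_{y,t}$ is $\chi_{X+Z}$ with $Z\in\fh'^*_{y,-t}$. Moreover $Z\in\fh'^*_{y',-t+}$, because $\chi$ is trivial on $H'_{y',t}$.

The quotient $A'/A$ embeds into $\fn_{y,t/2}/\fn_{y,t/2+}$. By Lemma \ref{Lemma-pairing}, all extensions of $\eta'|_A$ to $A'$ are conjugate under $J_y$, so they all occur in $V_y$. One of them is trivial on $J_{y',+}$, since $\eta'$ is trivial on $A\cap J_{y',+}=H'_{y',t+}J_{y,+}$. That one restricts to $\eta$.

(b) We may assume that $Y=X+f'$. Let $\eta$ be the character of $H'_{x,t}J_{x,+}$ that extends $\chi_Y$ and is trivial on $J_{x,+}$. We must show that $V_x$ contains $\eta$ if it contains $\chi_Y$. For $t/2<s\le t$ put $A_s=(H',H)_{x,(t,s)}$, so that $A_t=H_{x,t}$. Suppose that $s<t$ and that $V_x$ contains $\eta|_{A_{s+}}$. As $A_s/H_{x,t+}$ is abelian, $V_x$ contains some extension of this character to $A_s$. By Lemma \ref{Lemma-pairing} with $Z=f'$ and $y'=x'_{t-\eps}$, all extensions are conjugate under $H_{x,t-s}$. We conclude by descending induction on $s$.
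\end{proof}

\begin{Lemma}\label{Lemma-line}
Let $(V_y)$ be an $r$-system on $H$ with $r<\infty$. Write $P(t,Y)$ for the statement that $V_{x_t}$ contains the character $\chi_Y$ of $H_{x_t,t}$. Then $P(r,f)$ holds if and only if either $P(\eps,f)$ holds for all small $\eps$, or $P(t,Y)$ holds for some $0<t<r$ and some $Y\in S_t\setminus\{f\}$.
\end{Lemma}

\begin{proof}
Put $x=x_t$. Both groups $H_{x_{t\pm\eps},t\pm\eps}$ lie between $H_{x,t+}$ and $H_{x,t}$. Their images in $H_{x,t}/H_{x,t+}$ are the part of height $\le1$ for $t-\eps$, and the part of height $\ge1$ for $t+\eps$.

Let $t\le r$. By the definition of an $r$-system, $P(t-\eps,f)$ holds if and only if $P(t,Y)$ holds for some $Y$ that agrees with $f$ in heights $\le1$. By Lemma \ref{Lemma-slice}(c) this is equivalent to $P(t,f)$. In the same way, for $t<r$, Lemma \ref{Lemma-slice}(a) shows that $P(t+\eps,f)$ holds if and only if $P(t,Y)$ holds for some $Y\in S_t$. The claim follows, since $S_t=\{f\}$ for all but finitely many $t<r$.
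\end{proof}

Now let $G$ be quasi-split with a Whittaker datum. A \emph{chain} is a finite, possibly empty, sequence of pairs $(r_i,Y_i)$ with $r_1>\dots>r_n>0$, built as follows. We start with $G_1=G$. The element $Y_i$ lies in the set $S_{r_i}\setminus\{f\}$ of the group $G_i$, and the construction above produces the group $G_{i+1}$, its Whittaker datum and a character $\theta_i$. There is no infinite sequence of this kind, because the $G_i$ are eventually constant and the $r_i$ then lie in a fixed $\frac1N\bZ$.

Given a chain, put $H=G_{n+1}$ and $\theta=\prod_i\theta_i|_{H(F)}$, and let $y$ be the point $x_\eps$ for $H$. Let $J^i_{y,+}$ be the group attached to the $i$-th step. Then
$$K_{y,+}=J^1_{y,+}\cdots J^n_{y,+}H_{y,0+},$$
and $\hat\theta_y$ is $\theta_1\cdots\theta_{i-1}$ on $J^i_{y,+}$ and $\theta$ on $H_{y,0+}$. These objects do not change if we merge consecutive equal groups $G_i$ and multiply their characters. The \emph{type} of the chain is the character of $K_{y,+}$ that agrees with $\hat\theta_y$ on each $J^i_{y,+}$ and with $\theta\psi_f$ on $H_{y,0+}$, where $f$ belongs to the Whittaker datum of $H$.

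\begin{Lemma}\label{Lemma-chains}
\begin{enumerate}[(a)]
\item A representation $V$ of $G(F)$ satisfies $\Hom(\cW_G,V)\neq0$ if and only if it contains the type of some chain. More precisely, the summand of $\cW_G$ indexed by $(t,Y)$ in Lemma \ref{Lemma-GG} accounts for the chains that begin with $(t,Y)$.
\item The pair $(H,\theta)$ of a chain represents an index $(\phi,I)$ in {\rm(R5)}. The resulting map from chains to wild parameters $\phi$ is bijective.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), apply Lemma \ref{Lemma-GG} once, and then Lemmas \ref{Lemma-descent} and \ref{Lemma-line} in turn. The process stops because there are no infinite chains.

For (b), let $T$ be a tame torus and let $\Omega(T)$ be the group of continuous homomorphisms $P_F\to\wh T(\Ql)$. By class field theory, $\Omega(T)$ is the direct limit, along norm maps, of the character groups of $T(E)_{0+}$ for tame $E/F$. It is filtered by depth, and the characters $\Psi\circ\tr_{E/F}$ identify its graded piece of depth $t$ with $\ft^*_{[t]}$. If $T$ is a maximal torus of $H$, let $\Omega_H$ be the set of Galois-invariant elements of $\Omega(T)/W_H$. This set does not depend on $T$.

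A non-trivial element of $\Omega_H$ has a depth $t>0$, and its leading term is a non-zero invariant element of $\ft^*_{[t]}/W_H$. By Lemma \ref{Lemma-slice}(a), this leading term comes from a unique $Y\in S_t\setminus\{f\}$. Let $H'$, $T'$ and $X$ be attached to $(t,Y)$, and let $\omega\in\Omega(T')$ be the element defined by the character of this step. Then $\omega$ has leading term $X$ and is fixed by $W_{H'}$ and by the Galois group. The stabilizer of $X$ in $W_H$ is $W_{H'}$. Multiplication by $\omega$ is therefore a bijection from the elements of $\Omega_{H'}$ of depth less than $t$ to the elements of $\Omega_H$ with leading term $X$.

Iterating, we find that sending a chain to the element $\phi$ defined by $\theta$ is a bijection onto $\Omega_G$. We also find that the centralizer of $\phi$ in $\wh G$ is $\wh H$.

As $p\nmid|W_G|$, every finite $p$-subgroup of $\wh G(\Ql)$ lies in a maximal torus. So the wild parameters form a subset of $\Omega_G$. Conversely, given a chain with last torus $T\subset H$, compose the parameter of $\theta|_{T(F)}$ with a tame $L$-embedding ${}^LT\to{}^LG$ as in \cite{Kal}. The result extends $\phi$ and induces on $\wh H$ the outer action dual to $H$. Thus $\phi$ is a wild parameter, and $(H,\theta)$ represents an index $(\phi,I)$.
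\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-main}(b)]
Fix a wild parameter $\phi$. Consider its chain, with index $(\phi,I)$ and quasi-split group $H=G_{\phi,I}$. Let $U$, $f$, $\rho^\vee$, $x=x_0$ and $y=x_\eps$ refer to the Whittaker datum of $H$ given by the chain. Lemma \ref{Lemma-GG} and (R5), applied to $\rho=\Ind_{H_{y,0+}}^{H_x}\psi_f$, give
$$\cP:=\cI(\cW_H^0)\simeq\cind_{K_{x,0+}H_{y,0+}}^{G(F)}(\kappa_x\otimes\psi_f).$$

We claim that $\Hom(\cP,V)\ne0$ if and only if $V$ contains the type of the chain. The $\hat\theta_x$-eigenspace of $V$ has the form $\kappa_x\otimes V_0$ for a representation $V_0$ of $K_x/K_{x,0+}$. The space $\Hom(\cP,V)$ is the $\psi_f$-eigenspace of $H_{y,0+}$ in $V_0$. On the other hand,
$$K_{y,+}=K_{x,+}U_1\cdots U_nU_{x,0},$$
where $U_i\subset(G_i)_{x,r_i/2}$ is attached to the roots of $G_i$ outside $G_{i+1}$ that are positive on $\rho^\vee$. The type is trivial on the $U_i$ and equals $\psi_f$ on $U_{x,0}$.

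The space of vectors in $\kappa_x$ fixed by $U_1\cdots U_n$ is non-zero, and $U_{x,0}$ acts trivially on it. This is shown in the proof of \cite[Lemma 4]{Fi2}, which makes no use of cuspidality. The quadratic twist plays no role, since it is trivial on pro-$p$ groups. The eigenspace of the type in $V$ is thus $\kappa_x^{U_1\cdots U_n}\otimes\Hom(\cP,V)$, and the claim follows.

The type of each chain restricts to the character $\hat\theta_x$ of its own index. By Lemma \ref{Lemma-chains}, the component $\cW_G^\phi$ is therefore a direct summand of a single term in Lemma \ref{Lemma-GG}. In particular it is finitely generated and projective. By the same lemma and the claim, it has the same simple quotients as $\cP$.

If two finitely generated projective objects have the same simple quotients, each is a direct summand of a finite power of the other. The centers of their endomorphism rings are then identified, compatibly with the action of $\cZ_G$. Both rings are commutative here, by (R2). We obtain isomorphisms of $\cZ_G$-algebras
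$$\End(\cW_G^\phi)\simeq\End(\cP)\simeq\cE_H^0 .$$
Under them, the map $\cR_{G,\phi}\to\End(\cW_G^\phi)$ induced by $\mathrm L_G$ becomes $\FS_H:\cR_H^0\to\cE_H^0$. This is an isomorphism by part (a). Taking the product over $\phi$ completes the proof.
\end{proof}

\end{document}
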